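\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\title[Proper self-maps of universal covers]{Proper self-maps of universal covers
and K\"ahler hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dbar}{\overline{\partial}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
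\newtheorem{ques}[thm]{Question}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the proper holomorphic self-maps of the universal cover
of any compact K\"ahler hyperbolic manifold. Up to automorphisms, they are
finite Blaschke products acting on disc factors. In particular, Alexander's
theorem for the unit ball extends to the universal cover of every compact
K\"ahler manifold of negative curvature and dimension at least 2.
The cover is not assumed to be a bounded domain or to be contractible.
The proof rests on a bound for the trace of a K\"ahler form
which holds uniformly for all iterates of a map.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Alexander says that a proper holomorphic self-map
of the unit ball $\BB^n$ is an automorphism when $n\geq 2$ \cite{Alexander}.
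For $n=1$, the finite Blaschke products are counterexamples. The ball
is the basic example of the universal cover of a negatively curved compact
K\"ahler manifold, and this leads to the following problem.

\begin{ques}\label{ques:main}
Let $M$ be the universal cover of a compact K\"ahler manifold $X$.
Suppose that $X$ has negative sectional curvature or, more generally,
that $X$ is K\"ahler hyperbolic. If $M$ has no disc as a direct factor,
is every proper holomorphic map $M\to M$ an automorphism?
\end{ques}

Following Gromov, a compact complex manifold is {\em K\"ahler hyperbolic}
if it has a K\"ahler form whose pullback to the universal cover is
the differential of a bounded 1-form \cite{Gromov}. This class contains
the compact K\"ahler manifolds of negative sectional curvature and
the compact quotients of bounded symmetric domains. It is closed under
products and under passing to complex submanifolds.

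The answer to Question \ref{ques:main} is known to be yes when
\begin{itemize}
\item[\textup{(1)}] $M$ is a ball \cite{Alexander},
\item[\textup{(2)}] $M$ is an irreducible bounded symmetric domain
\cite{TH,Tu,BJ}, or
\item[\textup{(3)}] $M$ is a product of such domains \cite{Seo}.
\end{itemize}
We know of no earlier result for a cover that is not symmetric, nor of
a place where the question is stated in this generality.
Here we give a positive answer in all cases.

\begin{theo}\label{theo:negative}
Let $X$ be a compact K\"ahler manifold of negative sectional curvature
and dimension at least 2. Then every proper holomorphic self-map of the
universal cover of $X$ is an automorphism.
\end{theo}

This applies to the manifolds of Mostow--Siu, Deraux, and Stover--Toledo,
which are not covered by the ball \cite{MS,Deraux,ST}.
It is a special case of the next theorem, which also accounts for
disc factors. We write $\DD$ for the unit disc.

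\begin{theo}\label{theo:main}
Let $M$ be the universal cover of a compact K\"ahler hyperbolic manifold.
Then there is a biholomorphism $M\cong \DD^r\times M'$, for some $r\geq 0$,
such that every proper holomorphic map $f\colon M\to M$ has the form
\[
f=\phi\circ (b_1\times\cdots\times b_r\times \id_{M'}),
\]
with $\phi$ an automorphism of $M$ and $b_1,\ldots,b_r$ finite Blaschke
products.
\end{theo}

For a contractible cover, we can also treat maps to a second manifold.

\begin{theo}\label{theo:two}
Let $X$ and $Y$ be compact complex manifolds of the same dimension, with
universal covers $M$ and $N$. Suppose that $X$ is K\"ahler hyperbolic,
$M$ is contractible, and $Y$ is Kobayashi hyperbolic.
If there is a proper holomorphic map $M\to N$, then $M$ and $N$
are biholomorphic.
\end{theo}

\begin{rem}
In the setting of Theorem \ref{theo:two}, all proper holomorphic maps
$M\to N$ are then described by Theorem \ref{theo:main}.
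It also follows that there is no proper holomorphic map, in either direction,
between $\BB^2$ and the universal cover of a Mostow--Siu surface.
The contractibility of $M$ cannot be omitted
(Proposition \ref{prop:example}).
\end{rem}

The estimate behind these results gives a lower bound for Jacobians.
For a holomorphic map $f\colon (M,\omega_M)\to (N,\omega_N)$ of K\"ahler
manifolds of dimension $n$, define the function $\Jac f\geq 0$ by
$f^*\omega_N^n=(\Jac f)\,\omega_M^n$.

\begin{theo}\label{theo:jacobian}
Let $M$ be the universal cover of a compact K\"ahler hyperbolic manifold $X$,
with a K\"ahler metric pulled back from $X$. Let $N$ be a K\"ahler manifold
of the same dimension. Then there is a constant $c>0$ such that
\[
\sup_M\Jac f\geq c
\]
for every proper holomorphic map $f\colon M\to N$, whatever its degree.
\end{theo}

Here is an outline of the proof of Theorem \ref{theo:main} when $\Aut(M)$
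is discrete. Suppose that $f$ is a proper self-map whose degree is
minimal among those greater than 1. Theorem \ref{theo:jacobian}, applied
to the iterates of $f$, shows that $f$ has fibers of arbitrarily large diameter.
Near such fibers, translates of $f$ converge to proper maps of smaller degree,
that is, to automorphisms. So $f$ is close to an automorphism throughout the
region where its fibers have large diameter. A Bochner inequality for the
K\"ahler--Einstein metric implies that Brownian motion leaves this region
in finite expected time. On the other hand, the region can be described
by the displacement of finitely many automorphisms, and this description
shows that the expected time is infinite.

\subsection{Related results}

\subsubsection{Domains with regular boundary.}
Alexander's theorem was extended to strictly pseudoconvex domains by Pinchuk,
and to pseudoconvex domains with real analytic boundary by Bedford--Bell
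\cite{Pinchuk,BB}. It is conjectured to hold for all smoothly bounded
pseudoconvex domains, a problem that we do not address. Those results give
nothing beyond the ball for Question \ref{ques:main}, since a bounded domain
with $C^2$ boundary and a compact quotient is biholomorphic to the ball
\cite{Wong,Rosay}.

\subsubsection{Bounded holomorphic functions.}
Yau asked whether a complete simply connected K\"ahler manifold of
curvature at most $-1$ has enough bounded holomorphic functions to map it onto
a bounded domain \cite[Problem 38]{Yau-problems}. According to a recent
preprint, pinched negative curvature alone does not give bounded holomorphic
coordinates \cite{OpenAI}. Our arguments use bounded holomorphic functions
only on the symmetric factor of $M$. For some of the manifolds in Theorem
\ref{theo:main}, bounded holomorphic functions do not separate
points (Proposition \ref{prop:example}).

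\subsubsection{Sources of the techniques.}
Lemma \ref{lem:trace} is an integration by parts against a bounded
primitive, as in \cite{Gromov}. The technique of applying the trace, divided
by the degree, to every iterate of a self-map appears in Kawakami--Totaro's
proof of Bott vanishing for varieties with an int-amplified endomorphism
\cite{KT}, which extends a toric argument of Fujino \cite{Fujino}.
We use it in Proposition \ref{prop:bounded}. For domains in $\C^n$,
limits of proper maps of bounded degree were studied by Klingenberg--Pinchuk
\cite{KP}. Random paths on covering spaces, and translates of a bounded
function that approach its supremum, are familiar from the work of
Lyons--Sullivan and Lin \cite{LS,Lin}.

\subsubsection{Manifolds with ample canonical bundle.}
A K\"ahler hyperbolic manifold has ample canonical bundle. Our proof needs
the bounded primitive, and it leaves the following question open.

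\begin{ques}
Does Theorem \ref{theo:main} hold for surjective proper self-maps of the
universal cover of every compact complex manifold with ample canonical bundle?
\end{ques}

\subsection{Notation and terminology}
Manifolds are connected unless we say otherwise. Throughout, $X$ is a compact
K\"ahler hyperbolic manifold of dimension $n\geq 1$ and $M$ is its universal
cover. We fix a K\"ahler form $\alpha$ on $M$, pulled back from $X$, and a
bounded real 1-form $\eta$ with $\alpha=d\eta$.
Distances on a cover of a compact manifold are measured in a metric pulled back
from that manifold. Any two such metrics are bi-Lipschitz equivalent.
We write $B(z,r)$ for a metric ball and $\DD_s$ for the disc
of radius $s$ in $\C$.

Since $\alpha$ is exact, $M$ has no compact analytic subset of positive
dimension. So a proper holomorphic map $f$ from $M$ to a complex manifold $N$
of dimension $n$ has finite fibers. It is therefore an open surjective map
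of some finite degree $d$, and its fibers vary continuously.
The trace of a holomorphic function $h$ on $M$ is the holomorphic function
\[
(\Tr_f h)(w)=\sum_{f(z)=w}h(z),
\]
where points are counted with multiplicity. We put
\[
D_f(z)=\diam f^{-1}(f(z)).
\]
This is a continuous function on $M$, constant on the fibers of $f$.

\section{Traces of K\"ahler forms and limits of proper maps}

This section contains the proof of Theorem \ref{theo:jacobian}. We then
use the same estimate to show that limits of translates
of a proper map are proper (Proposition \ref{prop:limit}).

\subsection{The trace inequality}

The next lemma bounds the trace of $\alpha$ under a finite map, divided
by the degree, independently of the map.

\begin{lem}\label{lem:trace}
There is a constant $C_0$, depending only on $\alpha$ and $\eta$, with the
following property. Let $(V,\beta)$ be a K\"ahler manifold of dimension $m$,
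and let $Z$ be a possibly disconnected complex manifold of pure dimension $m$.
Let $p\colon Z\to V$ be a finite holomorphic map of degree $d$,
and let $\phi\colon Z\to M$ be holomorphic. Then
\[
\int_Z(\chi\circ p)^2\,\phi^*\alpha\wedge p^*\beta^{m-1}
\leq C_0\, d\int_V i\partial\chi\wedge\dbar\chi\wedge\beta^{m-1}
\]
for every real smooth function $\chi$ on $V$ with compact support.
\end{lem}

\begin{proof}
Write $\eta=\theta+\overline{\theta}$ with $\theta$ of type $(1,0)$.
Since $\eta$ is bounded, we have $i\theta\wedge\overline{\theta}\leq a\alpha$
for some constant $a$. Put $\psi=\chi\circ p$, which has compact support,
and $\Theta=p^*\beta^{m-1}$. The formula
\[
\langle u,v\rangle=\int_Z iu\wedge\overline{v}\wedge\Theta
\]
defines a positive semidefinite Hermitian form on compactly supported
$(1,0)$-forms. Let $I$ be the integral to be bounded. As $\Theta$ is closed,
Stokes's theorem and the Cauchy--Schwarz inequality give
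\begin{align*}
I&=-2\int_Z\psi\, d\psi\wedge\phi^*\eta\wedge\Theta
=-4\operatorname{Re}\int_Z\partial\psi\wedge
\overline{\psi\phi^*\theta}\wedge\Theta\\
&\leq 4\,\|\partial\psi\|\,\|\psi\phi^*\theta\|
\leq 4\,\|\partial\psi\|\,(aI)^{1/2}.
\end{align*}
Hence $I\leq 16a\|\partial\psi\|^2$. Finally,
$\|\partial\psi\|^2=d\int_V i\partial\chi\wedge\dbar\chi\wedge\beta^{m-1}$.
\end{proof}

\begin{rem}\label{rem:kobayashi}
Take $Z=V=\C$ and $p=\id$. There are cutoff functions on $\C$ that equal 1
on a given disc and have arbitrarily small Dirichlet integral. So every
holomorphic map $\C\to M$ is constant. By Brody's theorem \cite{Brody},
this recovers Gromov's observation that $X$ is Kobayashi hyperbolic.
\end{rem}

\begin{proof}[Proof of Theorem \ref{theo:jacobian}]
Let $f\colon M\to N$ be proper of degree $d$, and put $s=\sup\Jac f$.
Then $s>0$, and we can suppose that $s$ is finite. If
$\lambda_1,\ldots,\lambda_n$ are the eigenvalues of $f^*\omega_N$
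with respect to $\omega_M$, the inequality of arithmetic and geometric
means gives
\begin{align*}
\omega_M\wedge f^*\omega_N^{n-1}
&=\Big(\frac1n\sum_{j}\prod_{l\neq j}\lambda_l\Big)\omega_M^n\\
&\geq (\Jac f)^{(n-1)/n}\,\omega_M^n\geq s^{-1/n}f^*\omega_N^n.
\end{align*}
Fix a nonzero real smooth function $\chi$ on $N$ with compact support,
and a constant $b$ with $\omega_M\leq b\alpha$.
Lemma \ref{lem:trace}, with $p=f$ and $\phi=\id$, yields
\[
s^{-1/n}\,d\int_N\chi^2\omega_N^n
\leq b\,C_0\,d\int_N i\partial\chi\wedge\dbar\chi\wedge\omega_N^{n-1}.
\]
The degree cancels, leaving a positive lower bound for $s$
that does not depend on $f$.
\end{proof}

\subsection{Limits of translates}

In this subsection, $N$ is the universal cover of a compact Kobayashi
hyperbolic manifold of dimension $n$. By Remark \ref{rem:kobayashi}, we may take
$N=M$. The Kobayashi metrics of $M$ and $N$ are comparable to the
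given metrics, because the quotients are compact and hyperbolic.
So all holomorphic maps $M\to N$ are Lipschitz, with a common constant.
For proper maps, there is also a bound in the opposite direction.

\begin{lem}\label{lem:lift}
For every positive integer $d$ and every $r>0$, there is a number
$\lambda(d,r)$ with the following property. Let $f\colon M\to N$ be a proper
holomorphic map of degree at most $d$. If $\dist(f(z),w)\leq r$, then
some point of $f^{-1}(w)$ is within distance $\lambda(d,r)$ of $z$.
\end{lem}

\begin{proof}
Using finitely many charts on the compact quotient of $N$, choose $\delta>0$
such that any two points of $N$ at distance at most $\delta$ lie in
$\iota(\DD_{1/4})$ for some nonconstant holomorphic map
$\iota\colon\DD\to N$. By subdividing a path from $f(z)$ to $w$, it is enough
to treat $r=\delta$. Choose $\iota$ for the points $f(z)$ and $w$.

The analytic set $\{(t,x)\in\DD\times M:\iota(t)=f(x)\}$ is locally defined
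by $n$ equations and is finite over $\DD$. So it has pure dimension 1.
Let $Z$ be its normalization, with projections $p\colon Z\to\DD$ and
$\phi\colon Z\to M$. Then $p$ is finite of degree at most $d$,
and $\phi$ is nonconstant on every component of $Z$.

In the rest of the proof we measure lengths and areas by $\alpha$.
Let $a(s)$ be the area of $\phi$ on $p^{-1}(\DD_s)$, and let $\ell(s)$
be the length of $\phi$ on $p^{-1}(\partial\DD_s)$. Lemma \ref{lem:trace},
with a fixed cutoff function, gives $a(1/2)\leq C_1d$. If $\partial\DD_s$
contains no critical value of $p$, then
$\ell(s)^2\leq 2\pi s\,d\,a'(s)$ by the Cauchy--Schwarz inequality.
Integrating, we find such an $s\in(1/4,1/2)$ with $\ell(s)\leq C_2d$.
The constants $C_1$ and $C_2$ depend only on $\alpha$ and $\eta$.

Choose a connected component $\Sigma$ of $p^{-1}(\overline{\DD}_s)$ with
$z\in\phi(\Sigma)$. It maps onto $\overline{\DD}_s$, and so $\phi(\Sigma)$
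meets $f^{-1}(w)$. It remains to bound the diameter of $\phi(\Sigma)$.

By Lelong's inequality in finitely many charts of $X$, there are constants
$\epsilon,\kappa>0$, depending only on $\alpha$, as follows.
If $q\in\phi(\Sigma)$ is at distance more than $\epsilon$ from
$\phi(\partial\Sigma)$, then the part of $\Sigma$ mapping to $B(q,\epsilon)$
has area at least $\kappa$. Take a maximal $4\epsilon$-separated subset
of $\phi(\Sigma)$. At most $C_1d/\kappa$ of its points are at distance more than
$\epsilon$ from $\phi(\partial\Sigma)$. The other points give a
$2\epsilon$-separated subset of $\phi(\partial\Sigma)$, which is a union of at
most $d$ closed curves of total length at most $C_2d$. So there are at most
$d+C_2d/(2\epsilon)$ of them. Thus the number of balls of radius $4\epsilon$
needed to cover $\phi(\Sigma)$ is bounded in terms of $d$.
Since $\phi(\Sigma)$ is connected, so is its diameter.
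\end{proof}

\begin{prop}\label{prop:limit}
Let $f\colon M\to N$ be a proper holomorphic map of degree $d$, and let
$(z_k)$ be a sequence in $M$. After passing to a subsequence, there are deck
transformations $\gamma_k$ of $M$ and $\gamma_k'$ of $N$ such that
$\gamma_k^{-1}z_k$ converges and $\gamma_k'\circ f\circ\gamma_k$ converges
locally uniformly to a proper holomorphic map $g\colon M\to N$. Moreover:
\begin{itemize}
\item[\textup{(1)}] If $D_f(z_k)$ is bounded, then $\deg g=d$.
\item[\textup{(2)}] If $D_f(z_k)\to\infty$, then $\deg g<d$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $\gamma_k$ and $\gamma_k'$ so that the points $x_k=\gamma_k^{-1}z_k$
and $w_k=\gamma_k'f(z_k)$ stay in compact sets, and put
$f_k=\gamma_k'\circ f\circ\gamma_k$. The maps $f_k$ are uniformly Lipschitz.
So, along a subsequence, $x_k$ converges, $w_k$ converges to a point $w$,
and $f_k$ converges locally uniformly to a holomorphic map $g$.

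List the points of $f_k^{-1}(w_k)$, with multiplicity, as
$x_k^1=x_k,x_k^2,\ldots,x_k^d$. After renumbering and passing to a further
subsequence, there is an integer $e$ with $1\leq e\leq d$ such that $x_k^j$
converges for $j\leq e$ and leaves every compact set for $j>e$.
We have $e=d$ in case (1) and $e<d$ in case (2).

Suppose that $\dist(g(z),w)<r$. For large $k$ we have
$\dist(f_k(z),w_k)\leq r$. By Lemma \ref{lem:lift}, $z$ is then within
$\lambda(d,r)$ of some $x_k^j$, and necessarily $j\leq e$ for large $k$.
Therefore $g^{-1}(B(w,r))$ is bounded for every $r$. That is, $g$ is proper.

Let $U$ be a relatively compact open neighborhood of $g^{-1}(w)$.
Then $w\notin g(\partial U)$. By the stability of the topological degree,
the equation $f_k=w_k$ has exactly $\deg g$ solutions in $U$ for large $k$,
counted with multiplicity. These solutions are $x_k^1,\ldots,x_k^e$.
So $\deg g=e$.
\end{proof}

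\section{Maps whose fibers have bounded diameter}

We now study proper maps $f$ for which the function $D_f$ is bounded.
They have degree 1 in two situations: when $M$ is contractible,
and when $f$ is a self-map.

\subsection{Contractible covers}

\begin{proof}[Proof of Theorem \ref{theo:two}]
Choose a proper holomorphic map $f\colon M\to N$ of the smallest possible
degree. By Proposition \ref{prop:limit}(2), $D_f$ is bounded. Together with
Lemma \ref{lem:lift}, this shows that for each $r$, the inverse images of the
balls of radius $r$ in $N$ have uniformly bounded diameter.

Since $M$ is contractible and $X$ is compact, $M$ is uniformly contractible.
This means that for each $r$ there is an $r'$ such that every ball of radius
$r$ contracts inside the concentric ball of radius $r'$. Lift triangulations
of $X$ and $Y$ to $M$ and $N$. Define $h\colon N\to M$ on each vertex $v$ by
choosing $h(v)\in f^{-1}(v)$. Adjacent vertices go to points at bounded
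distance. By uniform contractibility, $h$ extends over the successive skeleta
to a continuous map under which the images of simplices have bounded diameter.

As $f$ is Lipschitz, $f\circ h$ is at bounded distance from $\id_N$.
In particular, $h$ is proper. Moreover, $f(h(f(z)))$ is at bounded distance
from $f(z)$, and so $h\circ f$ is at bounded distance from $\id_M$.
The same extension procedure on the cells of $M\times[0,1]$ now gives
a homotopy from $h\circ f$ to $\id_M$ whose tracks have bounded diameter.
Such a homotopy is proper. Hence $\deg h\cdot\deg f=1$.
So $f$ has degree 1, and it is biholomorphic.
\end{proof}

\subsection{Self-maps}

The canonical bundle of $X$ is ample, by Gromov and Chen--Yang
\cite[0.4.C]{Gromov}, \cite[Theorem 2.11]{CY}. By Aubin and Yau, $X$ therefore
has a unique K\"ahler form $\omega$ with $\Ric(\omega)=-\omega$
\cite{Aubin,Yau-Ricci}. From now on, distances and Jacobians on $M$ refer to
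$\omega$. We write $\Delta u=\tr_\omega(i\partial\dbar u)$,
a positive multiple of the Laplace--Beltrami operator.

\begin{lem}\label{lem:schwarz}
Every holomorphic map $f\colon M\to M$ satisfies $\Jac f\leq 1$.
If equality holds at one point, then $f$ is an automorphism and an isometry.
In particular, all automorphisms of $M$ are isometries.
\end{lem}

\begin{proof}
The inequality is Yau's Schwarz lemma for volume forms \cite{Yau-Schwarz}.
Near a point where equality holds, the function $u=\log\Jac f\leq 0$ satisfies
$i\partial\dbar u=f^*\omega-\omega$, by the Einstein equation. Hence
\[
\Delta u=\tr_\omega f^*\omega-n\geq n(e^{u/n}-1)\geq u.
\]
By the strong maximum principle for $\Delta-1$, the closed set $\{\Jac f=1\}$
is open. So $u=0$ on $M$, and $f^*\omega=\omega$. A local isometry from a
complete simply connected manifold to itself is bijective. Finally,
an automorphism has Jacobian 1, by the inequality for the map and its inverse.
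\end{proof}

\begin{prop}\label{prop:bounded}
Let $f\colon M\to M$ be a proper holomorphic map with $D_f$ bounded.
Then $f$ is an automorphism.
\end{prop}

\begin{proof}
Every iterate $f^k$ is proper. By Theorem \ref{theo:jacobian}
and the chain rule,
\[
c\leq\sup\Jac(f^k)\leq(\sup\Jac f)^k
\]
for all $k\geq 1$. Therefore $\sup\Jac f=1$. Choose points $z_k$ with
$\Jac f(z_k)\to 1$, and let $g$ be a limit as in Proposition \ref{prop:limit}.
Then $\Jac g=1$ at the point $\lim\gamma_k^{-1}z_k$, and so $g$ is an
automorphism by Lemma \ref{lem:schwarz}. By Proposition \ref{prop:limit}(1),
$\deg f=\deg g=1$.
\end{proof}

\section{The factor with discrete automorphism group}

We will use the splitting theorem of Nadel and Frankel
\cite{Nadel}, \cite[Theorem 0.1]{Frankel}.

\begin{thm}\label{thm:frankel}
A compact complex manifold with ample canonical bundle has a finite \'etale
cover of the form $X_1\times X_0$, where the universal cover of $X_1$ is a
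bounded symmetric domain and the universal cover of $X_0$ has discrete
automorphism group. Either factor may be a point.
\end{thm}

A finite \'etale cover of $X$ is again K\"ahler hyperbolic. So we can assume
that $X=X_1\times X_0$. Write $M=\Omega\times M_0$ for the corresponding
decomposition, and let $\pi\colon M\to M_0$ be the projection. The metric
$\omega$ is the product of the K\"ahler--Einstein metrics of the factors.
Let $\Gamma_0$ be the deck group of $M_0\to X_0$, and put $A=\Aut(M_0)$.
This is a discrete group of isometries, and so it acts properly on $M_0$.

We have
\begin{equation}\label{eq:aut}
\Aut(M)=\Aut(\Omega)\times A.
\end{equation}
Indeed, $M$ has no flat de Rham factor, and so an isometry permutes the
irreducible de Rham factors. Those of $\Omega$ are symmetric.
None of those of $M_0$ is symmetric, because $A$ is discrete.

The goal of this section is to show that a proper self-map of $M$ acts on $M_0$
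by an element of $A$ (Proposition \ref{prop:rigid}). That is vacuous if $M_0$
is a point, and so we assume in this section that $\dim M_0>0$. Fix a compact set
$Q\subset M_0$ with $\Gamma_0Q=M_0$. For $t>0$, the set
\[
E_t=\{\sigma\in A:\dist(q,\sigma q)\leq t\text{ for some }q\in Q\}
\]
is finite.

\subsection{A Bochner inequality}

We measure the separation of two maps by Calabi's diastasis \cite{Calabi}.
The K\"ahler--Einstein metric on $M_0$ is real analytic. So a local potential
can be written as $\Phi(y,\overline{y})$ with $\Phi$ holomorphic
in both arguments. The {\em diastasis} is
\[
\Psi(y,y')=\Phi(y,\overline{y})+\Phi(y',\overline{y'})
-\Phi(y,\overline{y'})-\Phi(y',\overline{y}).
\]
It does not depend on the coordinates or on the potential. Since $X_0$ is compact,
$\Psi$ is a $\Gamma_0$-invariant real analytic function defined for all
pairs of points at distance less than some positive constant.

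\begin{lem}\label{lem:bochner}
The following statements hold for all sufficiently small $\epsilon>0$.
\begin{itemize}
\item[\textup{(1)}] If $0<\dist(y,y')<\epsilon$, then $0<\Psi(y,y')\leq 1$.
\item[\textup{(2)}] Let $z\in M$, and let $h\colon B(z,1)\to M_0$ be a
holomorphic map with $\dist(h,\pi)<\epsilon$ on $B(z,1)$ and
$h(z)\neq\pi(z)$. Then $\Delta\log\Psi(\pi,h)\geq 1/2$ at $z$.
\end{itemize}
\end{lem}

\begin{proof}
In a small convex chart, put $y_s=y+s(y'-y)$. The fundamental theorem
of calculus gives
\begin{gather*}
\Psi(y,y')=\sum_{a,b}H_{a\overline{b}}(y,y')\,(y'-y)_a\,\overline{(y'-y)_b},\\
H_{a\overline{b}}(y,y')=\int_0^1\!\!\int_0^1
\Phi_{a\overline{b}}(y_s,\overline{y_t})\,ds\,dt.
\end{gather*}
The matrix $H(y,y')$ is Hermitian and depends smoothly on $(y,y')$, and $H(y,y)$
is the matrix of the K\"ahler--Einstein metric. This proves (1),
since $X_0$ is compact.

Suppose that (2) fails for data $(z_k,h_k)$ with $\epsilon_k\to 0$.
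After applying deck transformations and passing to a subsequence, $z_k$ converges
to a point $z$. Then $h_k\to\pi$ uniformly near $z$, hence with all derivatives.
In a chart around $\pi(z)$, regard $s_k=h_k-\pi$ as a holomorphic section of the
trivial bundle with Hermitian metric $H_k=H(\pi,h_k)$. We have
$\Psi(\pi,h_k)=|s_k|^2_{H_k}$. Let $F_k=\tr_\omega(i\Theta_{H_k})$ be the mean
curvature endomorphism of $H_k$. The usual curvature inequality for a holomorphic
section says that
\[
\Delta\log|s_k|^2_{H_k}\geq
-\frac{\langle F_ks_k,s_k\rangle_{H_k}}{|s_k|^2_{H_k}}
\]
wherever $s_k\neq 0$. The metrics $H_k$ converge smoothly near $z$ to
$H(\pi,\pi)$, which is the pulled-back metric on $\pi^*TM_0$. The mean curvature
of that metric is the Ricci endomorphism of $M_0$, namely $-\id$.
So the right side is at least $1/2$ at $z_k$ for large $k$, a contradiction.
\end{proof}

\subsection{Brownian motion and displacement functions}

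By Brownian motion we mean the diffusion generated by $\Delta$.
We write $\PP_z$ and $\EE_z$ for probability and expectation for paths
starting at $z$. A reference for its basic properties is \cite{Grigoryan}.
On a cover of a compact manifold, Brownian motion is defined for all time.
Its image under a Riemannian covering, or under projection to a factor of a
Riemannian product, is again Brownian motion. On a K\"ahler manifold,
plurisubharmonic functions are subharmonic. So a nowhere dense analytic subset
is polar, and a path that starts outside it almost surely never meets it.

For a nonempty finite subset $S$ of $A$, define a continuous function on $M_0$ by
\[
\rho_S(y)=\max_{\sigma\in S}\dist(y,\sigma y).
\]

\begin{lem}\label{lem:hitting}
For every positive integer $d$ and every $R>0$, there is a number $R'\geq R$
with the following property. Let $S$ be a nonempty subset of $A$ with at most
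$d$ elements, and let $y\in M_0$ satisfy $\rho_S(y)>R'$. Then the expected time
for Brownian motion from $y$ to reach $\{\rho_S\leq R\}$ is infinite.
\end{lem}

\begin{proof}
We can assume that $\{\rho_S\leq R\}$ is not empty. After conjugating $S$ by an
element of $\Gamma_0$ and moving $y$ accordingly, we then have $S\subset E_R$.
There are only finitely many such sets, and so it suffices to find $R'$
for one fixed $S$.

Let $C\subset\Gamma_0$ be the subgroup that commutes with every element of $S$,
and put $V=C\backslash M_0$. Then $\rho_S$ descends to a function $\rho$ on $V$.
This function is proper. Indeed, suppose that $\rho_S(\gamma q)\leq t$ with
$\gamma\in\Gamma_0$ and $q\in Q$. Then all entries of the tuple
$(\gamma^{-1}\sigma\gamma)_{\sigma\in S}$ lie in the finite set $E_t$,
and this tuple determines the coset $C\gamma$.

Every connected component of $\{\rho>R\}$ has a boundary point,
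at which $\rho=R$. So a component on which $\rho$ takes a value greater than
$R+1$ meets the compact set $\{\rho=R+1\}$. There are only finitely many such
components. Hence $\rho$ is bounded on the union of all relatively compact
components. Let $R'\geq R$ be a bound.

Now let $y\in V$ have $\rho(y)>R'$, and let $U$ be the component of $\{\rho>R\}$
that contains $y$. Then $U$ is unbounded and has compact boundary.
So it contains infinitely many disjoint balls of radius 1. Their volumes are
bounded below, because $V$ covers $X_0$. Thus $U$ has infinite volume.

Let $T$ be the exit time from $U$, and suppose that $\EE_yT$ is finite.
Then $U$ has a Dirichlet Green function $G$, which is positive and symmetric, and
\[
\EE_yT=\int_UG(y,x)\,dx.
\]
The function $x\mapsto\PP_x(T=\infty)$ is nonnegative and harmonic on $U$, and it
vanishes at $y$. So it vanishes on $U$. Fix $t>\rho(y)$. The set
$U\cap\{\rho=t\}$ is compact, and so $G(\cdot,y)\geq\kappa$ there for some
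$\kappa>0$. A path starting at a point $x\in U$ with $\rho(x)>t$ almost surely
leaves $U$, and it meets $U\cap\{\rho=t\}$ before doing so. Since $G(\cdot,y)$
is nonnegative and superharmonic, it follows that $G(x,y)\geq\kappa$.
But $U\cap\{\rho>t\}$ has infinite volume. This contradicts the
finiteness of $\EE_yT$.
\end{proof}

\subsection{Rigidity in the direction of \texorpdfstring{$M_0$}{M0}}

\begin{prop}\label{prop:rigid}
For every proper holomorphic map $f\colon M\to M$, there is an element
$\sigma\in A$ such that $\pi\circ f=\sigma\circ\pi$.
\end{prop}

\begin{proof}
Suppose not, and let $f$ be a counterexample of the smallest possible degree $d$.
By \eqref{eq:aut}, $f$ is not an automorphism. Put $f_0=\pi\circ f$.

Choose $\epsilon\in(0,1/2)$ so that Lemma \ref{lem:bochner} holds and so that
\begin{equation}\label{eq:gap}
\max_{y'\in\overline{B}(y,1)}\dist(\sigma y',\tau y')\geq 2\epsilon
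\end{equation}
for all $y\in M_0$ and all distinct $\sigma,\tau\in A$. To see that
\eqref{eq:gap} can be arranged, reduce to the case where $\tau=1$ and $y\in Q$.
If $\sigma\notin E_1$, the left side is greater than 1. For each of the finitely
many remaining $\sigma\neq 1$, the left side is a positive continuous
function on $Q$.

\medskip
\textbf{Step 1} (approximation by automorphisms).
We claim that there is an $R>0$ such that for each point $z$ of the open set
\[
W=\{z\in M:D_f(z)>R\},
\]
some $\sigma_z\in A$ satisfies
\begin{equation}\label{eq:close}
\dist(f_0,\sigma_z\circ\pi)<\epsilon\quad\text{on }\overline{B}(z,1).
\end{equation}
Otherwise, there are points $z_k$ with $D_f(z_k)\to\infty$ at which no such
element exists. By Proposition \ref{prop:limit}(2), translates
$\gamma_k'\circ f\circ\gamma_k$ converge along a subsequence to a proper self-map
$g$ of degree less than $d$. By the choice of $d$, we have
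$\pi\circ g=\sigma\circ\pi$ for some $\sigma\in A$. Let $\gamma_{k,0}$ and
$\gamma'_{k,0}$ be the components of $\gamma_k$ and $\gamma_k'$ in $\Gamma_0$.
Since $\gamma_k^{-1}z_k$ converges, the element
$(\gamma'_{k,0})^{-1}\sigma\gamma_{k,0}^{-1}$ satisfies \eqref{eq:close}
at $z_k$ for large $k$. This contradiction proves the claim.

By \eqref{eq:gap}, $\sigma_z$ is unique. For a fixed element of $A$, condition
\eqref{eq:close} is open in $z$. So $z\mapsto\sigma_z$ is locally constant on $W$.
Note that $W$ is a union of fibers of $f$. Also, $D_f$ is unbounded
by Proposition \ref{prop:bounded}, and so $W$ is not empty.

\medskip
\textbf{Step 2} (an upper bound for the exit time).
Let $(z_t)$ be Brownian motion on $M$, and let $T$ be its exit time from $W$.
The set
\[
P=\{z\in W:f_0(z)=\sigma_z\pi(z)\}
\]
is analytic in $W$. It is nowhere dense by the identity theorem,
because $f$ is a counterexample. Define a smooth function on $W\setminus P$ by
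\[
K(z)=-\log\Psi\big(\pi(z),\sigma_z^{-1}f_0(z)\big).
\]
Lemma \ref{lem:bochner} gives $K\geq 0$ and $\Delta K\leq-1/2$.

Exhaust $W\setminus P$ by relatively compact open sets, with exit times $T_j$.
For $z\in W\setminus P$ and $t>0$, Dynkin's formula gives
\[
0\leq\EE_zK(z_{\min(T_j,t)})\leq K(z)-\tfrac12\,\EE_z\min(T_j,t).
\]
Since $P$ is polar, $T_j$ increases to $T$ almost surely. We conclude that
\begin{equation}\label{eq:finite}
\EE_zT\leq 2K(z)<\infty\quad\text{for all }z\in W\setminus P.
\end{equation}
To finish the proof, we will find a nonempty open subset of $W$ on which
$\EE_zT=\infty$. Let $x\colon M\to\Omega\subset\C^l$ be the projection to
the bounded domain $\Omega$. There are two cases, according to whether $x$
is constant on every fiber of $f$.

\medskip
\textbf{Step 3} (the case where $x$ is not constant on some fiber).
Consider
\[
v=x-\frac1d(\Tr_fx)\circ f.
\]
This is a bounded holomorphic map $M\to\C^l$ whose sum over every fiber of $f$
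is zero. In the present case, $s=\sup|v|$ is positive. Here $|\cdot|$ is the
Euclidean norm.

We claim that $\{|v|>s-\delta\}\subset W$ for some $\delta>0$. If not, there
are points $z_k$ with $|v(z_k)|\to s$ and $D_f(z_k)\leq R$. Choose deck
transformations $\gamma_k$ and pass to a subsequence, so that $\gamma_k^{-1}z_k$
converges and $v\circ\gamma_k$ converges locally uniformly. The norm of the limit
map attains its maximum $s$, and so the limit is a constant vector
$v_\infty\neq 0$. The fiber through $z_k$ lies in $\overline{B}(z_k,R)$.
Hence the sum of $v$ over that fiber tends to $d\,v_\infty\neq 0$,
which is impossible. This proves the claim.

The function $u=s-|v|$ is nonnegative, bounded, continuous, and superharmonic.
So $u(z_t)$ is a nonnegative supermartingale. If $u(z)<\delta/2$, then with
probability at least $1/2$ we have $u(z_t)<\delta$ for all $t$, and hence
$T=\infty$. The open set $\{u<\delta/2\}$ is not empty,
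and so this contradicts \eqref{eq:finite}.

\medskip
\textbf{Step 4} (the case where $x$ is constant on every fiber).
This includes the case where $\Omega$ is a point. For $z\in W$, put
\[
S_z=\{\sigma_{z'}^{-1}\sigma_z:z'\in f^{-1}(f(z))\}\subset A.
\]
This set has at most $d$ elements. It is locally constant on $W$,
because the fibers of $f$ vary continuously and $\sigma_{z'}$
is locally constant in $z'$.

Let $z'$ lie in the fiber through $z$. Since $f_0(z)=f_0(z')$, inequality
\eqref{eq:close} at $z$ and at $z'$ gives
\[
\dist\big(\pi(z'),\sigma_{z'}^{-1}\sigma_z\pi(z)\big)<2\epsilon<1.
\]
Also, $\dist(z,z')=\dist(\pi(z),\pi(z'))$, because $x(z)=x(z')$. The maximum of
$\dist(z,z')$ over the fiber lies between $D_f(z)/2$ and $D_f(z)$. Therefore
\begin{equation}\label{eq:compare}
\tfrac12D_f(z)-1\leq\rho_{S_z}(\pi(z))\leq D_f(z)+1\quad\text{for all }z\in W.
\end{equation}

Let $R'$ be given by Lemma \ref{lem:hitting} for $d$ and $R+1$. Since $D_f$ is
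unbounded, $\{D_f>2R'+2\}$ is a nonempty open subset of $W$. Take a point $z$
in this set, and put $S=S_z$. By \eqref{eq:compare}, $\rho_S(\pi(z))>R'$.

Along a path starting at $z$, we have $S_{z_t}=S$ for all $t<T$. If $T$ is
finite, then $D_f(z_T)=R$. Letting $t$ tend to $T$ in \eqref{eq:compare}, we get
$\rho_S(\pi(z_T))\leq R+1$. So $T$ is at least the time at which the Brownian
motion $\pi(z_t)$ on $M_0$ first reaches $\{\rho_S\leq R+1\}$.
By Lemma \ref{lem:hitting}, $\EE_zT=\infty$. This again contradicts
\eqref{eq:finite}, and the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{theo:negative} and \ref{theo:main}}

For the symmetric factor we use the following known result. Seo showed that a
proper holomorphic map between bounded symmetric domains of the same dimension
is a product of maps between the irreducible factors \cite{Seo}. A proper
holomorphic map between irreducible bounded symmetric domains of the same
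dimension at least 2 is biholomorphic \cite[Theorem 1.1]{BJ}.
Together these give:

\begin{thm}\label{thm:symmetric}
Let $\Omega=\DD^r\times\Omega'$ be a bounded symmetric domain, where the
irreducible factors of $\Omega'$ have dimension at least 2. Then every proper
holomorphic self-map of $\Omega$ has the form
$\phi\circ(b_1\times\cdots\times b_r\times\id_{\Omega'})$, with
$\phi\in\Aut(\Omega)$ and $b_1,\ldots,b_r$ finite Blaschke products.
\end{thm}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Write $M=\Omega\times M_0$ as after Theorem \ref{thm:frankel}, write
$\Omega=\DD^r\times\Omega'$ as in Theorem \ref{thm:symmetric}, and put
$M'=\Omega'\times M_0$. Let $f\colon M\to M$ be proper and holomorphic.
By Proposition \ref{prop:rigid},
\[
f(x,y)=(h_y(x),\sigma y)
\]
for some $\sigma\in\Aut(M_0)$. If $\Omega$ is a point, we are done. Otherwise,
each $h_y$ is a proper holomorphic self-map of $\Omega$, and so it has the form
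in Theorem \ref{thm:symmetric}. It remains to see that $h_y$ does not
depend on $y$.

Use the Harish-Chandra realization of $\Omega$. Its Shilov boundary $\Sigma$ is
an orbit of the stabilizer of the origin, a compact linear group. So $\Sigma$
lies in a sphere for a suitable Hermitian norm. Automorphisms of $\Omega$, as well
as Blaschke products on the disc factors, extend continuously to
$\overline{\Omega}$ and map $\Sigma$ into $\Sigma$. Hence so does each $h_y$.

Fix $\zeta\in\Sigma$. The map $y\mapsto h_y(\zeta)$ is the pointwise limit, as
$t\to 1^-$, of the uniformly bounded holomorphic maps $y\mapsto h_y(t\zeta)$.
So it is holomorphic. It takes values in a sphere, and hence it is constant.
Thus $h_y-h_{y'}$ vanishes on $\Sigma$ for all $y$ and $y'$.
Since $\Sigma$ is the Shilov boundary, $h_y=h_{y'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:negative}]
The manifold $X$ is K\"ahler hyperbolic \cite{Gromov}, and so it suffices to show
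that $r=0$ in the decomposition just constructed. If $r>0$, then $(M,\omega)$ is
the Riemannian product of a disc and a complete manifold of positive dimension.
The second factor is noncompact, since $M$ has no compact analytic subset of
positive dimension. So $(M,\omega)$ contains isometric copies of arbitrarily
large Euclidean squares, and it is not Gromov hyperbolic. But $\omega$ is
bi-Lipschitz equivalent to the lift of the negatively curved metric on $X$,
which is Gromov hyperbolic. This is a contradiction.
\end{proof}

\section{Failure of Theorem \ref{theo:two} for non-contractible covers}

Branched proper maps between the universal covers of two different K\"ahler
hyperbolic manifolds do exist. The example below also shows that Theorem
\ref{theo:main} applies to manifolds that are not bounded domains.

\begin{prop}\label{prop:example}
For every $n\geq 3$, there is a compact K\"ahler hyperbolic manifold $X$ of
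dimension $n$ whose universal cover $M$ has a proper holomorphic map of degree 2
onto $\BB^n$, such that every bounded holomorphic function on $M$ is pulled back
from $\BB^n$. In particular, $M$ is not biholomorphic to a bounded domain.
\end{prop}

\begin{proof}
Let $Y=\Gamma\backslash\BB^n$ be a smooth compact ball quotient, and choose a
smooth divisor $B\in|2mK_Y|$ with $m$ large. Let $q\colon X\to Y$ be the
corresponding double cover. Its ramification divisor is ample on $X$ and maps
isomorphically to $B$. By the Lefschetz hyperplane theorem on $X$ and on $Y$,
the map $q$ induces an isomorphism of fundamental groups.
So $M=X\times_Y\BB^n$, and $M\to\BB^n$ is proper of degree 2.

The K\"ahler--Einstein form $\omega_Y$ has a bounded primitive on $\BB^n$.
Since $q^*K_Y$ is ample, $q^*\omega_Y+d\beta$ is a K\"ahler form for some smooth
1-form $\beta$ on $X$. This form has a bounded primitive on $M$.
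Thus $X$ is K\"ahler hyperbolic.

Let $h$ be a bounded holomorphic function on $M$, and let $\tau$ be the
involution of $M$ over $\BB^n$. Then $(h-h\circ\tau)^2$ descends to a bounded
holomorphic function $F$ on $\BB^n$ that vanishes on the inverse image of $B$.
Choose points $w_k$ with $|F(w_k)|\to\sup|F|$. After passing to a subsequence,
there are $\gamma_k\in\Gamma$ such that $\gamma_k^{-1}w_k$ and $F\circ\gamma_k$
converge. By the maximum principle, the limit function is a constant of absolute
value $\sup|F|$. It vanishes on the inverse image of $B$, which is
$\Gamma$-invariant. So $F=0$, and $h=h\circ\tau$.
\end{proof}

\end{document}
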